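\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title[Visible parts of regular and self-affine sets]{The Visibility Conjecture Fails for Ahlfors Regular and Self-Affine Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The visibility conjecture predicts that a compact set in $\R^d$ of dimension greater than $d-1$ has a $(d-1)$-dimensional visible part in almost every direction. We disprove it for Ahlfors $s$-regular sets, for every $d\ge2$ and every $s\in(d-1,d]$, and for strongly separated self-affine sets in the plane. The proof turns a finite arrangement of points and lines into a pattern of thin parallelograms, and propagates that pattern through a cylinder tree. The decay of the Favard length of the four-corner Cantor set already supplies a suitable arrangement. An arithmetic arrangement gives planar $s$-regular sets whose visible part has dimension at least $\min\{(s+2)/3,\,5/4\}-\eps$ in every direction. Conversely, the visible part of any planar $s$-regular set has dimension at most $(s+1)/2$ in almost every direction.
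\end{abstract}

\maketitle

\section{Introduction}

For a compact set $E\subset\R^d$ and a direction $e\in\mathbb S^{d-1}$, the \emph{visible part} of $E$ is
\[
\Vis_e(E):=\{z\in E: z+\lambda e\notin E\text{ for all }\lambda>0\}.
\]
It consists of the points of $E$ that are lit by parallel rays arriving from infinity in the direction $e$.

The sets $E$ and $\Vis_e(E)$ have the same projection onto $e^\perp$. Hence, if $\dim E>d-1$, the Marstrand--Mattila projection theorem gives $\dim\Vis_e(E)\ge d-1$ for almost every $e$. The \emph{visibility conjecture} asserts that equality holds for almost every $e$; see \cite{JJMO,Mat04}. Much of the work on this question concerns sets with additional structure, and we show that the conjecture fails in two of the main structured classes.

\subsection{A self-affine counterexample}
A compact set $E$ is \emph{(Ahlfors) $s$-regular} if it is the support of a measure $\mu$ with $\mu(B(z,\rho))\approx\rho^s$ for all $z\in E$ and $0<\rho\le1$. A compact set is \emph{strongly separated self-affine} if it is the disjoint union of finitely many images of itself under invertible affine contractions.

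For $K\subset\R^2$ and $\theta\in\R$, let $\Sol_\theta(K)$ be the set of $z\in K$ such that the line of slope $\theta$ through $z$ contains no other point of $K$. Such \emph{solitary} points are visible from both ends of the line.

\begin{theorem}\label{thm:affine}
For every $u<5/4$ there is a strongly separated self-affine set $K\subset\R^2$, which is also Ahlfors regular, such that
\[
\dim\Sol_\theta(K)\ge u\qquad\text{for every }\theta\in[0,1].
\]
\end{theorem}

\subsection{Estimates for regular sets of every dimension}
The same construction works at every dimension for which the conjecture has content.

\begin{theorem}\label{thm:regular}
Let $d\ge2$, $s\in(d-1,d]$ and $\eps>0$. There is a compact $s$-regular set $E\subset\R^d$ such that
\[
\dim\Vis_e(E)\ge d-1+\min\Big\{\frac{s-d+1}{3},\,\frac14\Big\}-\eps
\]
for almost every $e\in\mathbb S^{d-1}$, and for every $e$ if $d=2$.
\end{theorem}

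In the plane we complement this with an upper bound.

\begin{theorem}\label{thm:upper}
If $1<s\le2$ and $E\subset\R^2$ is compact and $s$-regular, then $\dim\Vis_e(E)\le(s+1)/2$ for almost every $e\in\mathbb S^1$.
\end{theorem}

Thus, for $1<s\le7/4$, the largest amount by which a planar $s$-regular set can violate the conjecture lies between $\frac13(s-1)$ and $\frac12(s-1)$. We do not determine the exact constant.

The conjecture is known for quasicircles and for graphs of continuous functions \cite{JJMO}, for fractal percolation \cite{AJJRS}, and for self-similar sets under hypotheses on their projections \cite{FF,JJSW}. Rossi \cite{Rossi} treated dominated self-affine sets satisfying a projection condition, in directions other than the limiting directions of their cylinders. In our example those limiting directions fill an interval. For arbitrary compact sets, Orponen \cite{Orp} proved the first almost sure bound smaller than $d$, and D\k{a}browski \cite{Dab} improved it to $d-1/6$. For $s$-regular sets, D\k{a}browski obtained the bound $s-\alpha(s-d+1)$ with $\alpha\approx0.183$. Theorem \ref{thm:upper} raises $\alpha$ to $1/2$ in the plane, while Theorem \ref{thm:regular} shows that the conjectured value $\alpha=1$ is false and that $\alpha$ cannot exceed $2/3$.

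We also recall a 2026 announcement that the conjecture fails for unrestricted compact planar sets, with $3/2$ as the optimal bound. We attribute it from memory to Orponen and Rutar, and have not been able to consult it. We do not use it, and we claim no priority for those statements, which would contain the case $s=2$ of Theorem \ref{thm:upper}. Our subject is the regular and self-affine classes, where the set is not allowed to change its behaviour from one scale to another.

Our construction resembles the approach to Favard length in Marshall's paper \cite{Mar}, which builds on Nazarov, Peres and Volberg \cite{NPV}. There one finds a finite pattern of heavily stacked cylinders and copies it inside successive blocks of the cylinder tree, with the result that most lines miss the set. One of our two examples, Proposition \ref{prop:fourcorner}, uses the decay of Favard length: a set missed by most lines is nearly transparent, so many sheared copies of it can be superimposed without hiding one another. This produces a finite pattern with more visible pieces than any single direction could accommodate. The resemblance is that we also copy a finite pattern through a cylinder tree, in our case using maps that magnify angles.

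Other ingredients come from the minimal distance problem for points and lines. The space of pointed lines and its rescalings are used by Cohen, Pohoata and Zakharov \cite{CPZ}. Stacking thin rescaled copies of a configuration is a device of Logunov and Zakharov \cite{LZ}. The number field configuration behind the exponent $5/4$ is, as we recall it, due to Pohoata \cite{Poh}. We prove everything we need from these three papers.

\subsection{Main results summary}
The general statement is Theorem \ref{thm:conversion}, which converts any finite configuration with large enough excess into a counterexample. Proposition \ref{prop:fourcorner} obtains such a configuration from the four-corner Cantor set, and this already disproves the conjecture for every $s$. Proposition \ref{prop:field} gives the exponents stated above.

\subsection{Outline of the paper}
Section \ref{sec:framework} defines configurations and patterns and states the conversion theorem. Section \ref{sec:uniform} builds a pattern that is evenly spread over positions and slopes. Section \ref{sec:propagation} propagates it and proves the conversion theorem. Section \ref{sec:upper} proves Theorem \ref{thm:upper}. Section \ref{sec:examples} presents the two configurations and calculates the exponents.

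\section*{Notation and Standing Assumptions}
\begin{itemize}
\item $\dim$ is Hausdorff dimension, $\#A$ is cardinality, and $[n]:=\{0,\dots,n-1\}$.
\item $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. Constants may depend on the fixed set, pattern or number field under discussion, but not on the scale.
\item $\mathcal N_w(E)$ is the open $w$-neighbourhood of $E$, and $\Fav(E)$ is the mean length of the orthogonal projections of a planar set $E$.
\item $C_0:=40000$.
\end{itemize}

\section{Configurations, Patterns and the Conversion Theorem}\label{sec:framework}

\subsection{Pointed lines}
We regard $\alpha=(x,y,\theta)\in\R^3$ as the point $(x,y)$ together with the line of slope $\theta$ through it. For $\alpha'=(x',y',\theta')$, put
\[
D(\alpha,\alpha'):=y'-y-\theta(x'-x).
\]
This vanishes exactly when the point of $\alpha'$ lies on the line of $\alpha$. Two sets $A,A'\subset\R^3$ are \textbf{unlinked} if $D$ has no zero on $A\times A'$ or on $A'\times A$.

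Given a \textbf{base point} $\omega=(x_0,y_0,\theta_0)$ and \textbf{ratios} $r,\eta>0$, define
\[
\Psi^{r,\eta}_\omega(x,y,\theta):=(x_0+rx,\ y_0+\theta_0rx+r\eta y,\ \theta_0+\eta\theta).
\]
The first two coordinates define an affine map $S$ of the plane, and the third records how $S$ acts on slopes. Direct substitution gives, for $\Psi=\Psi^{r,\eta}_\omega$,
\begin{equation}\label{eq:group}
\Psi\circ\Psi^{r',\eta'}_{\omega'}=\Psi^{rr',\eta\eta'}_{\Psi(\omega')},
\qquad
D(\Psi\alpha,\Psi\alpha')=r\eta\,D(\alpha,\alpha').
\end{equation}
In particular, these maps send unlinked sets to unlinked sets.

\subsection{The single-scale objects}
Our input is a finite set of pointed lines in which each line stays away from all the other points.

\begin{definition}
Let $0<w\le1$. A \textbf{$w$-configuration} is a finite set $\cX\subset[-3,3]^3$ with $|D(\alpha,\alpha')|\ge w$ for all distinct $\alpha,\alpha'\in\cX$. Its \textbf{excess} is $w\,\#\cX$.
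\end{definition}

If all the lines are parallel, the excess is at most an absolute constant. Large excess therefore requires lines of different slopes to pass through one another's gaps. The object that we shall iterate is a thickened version of a configuration. Write $U_h:=[0,1]\times[0,h]\times[0,1]$.

\begin{definition}
Let $Q,H\ge3$ and $m\ge1$ be integers. A \textbf{$(Q,H,m)$-pattern} in $U_h$ is a family of $mQH$ maps $\Psi_i=\Psi^{1/Q,1/H}_{\omega_i}$ whose images $\Psi_i(U_h)$ lie in $U_h$ and are pairwise unlinked. Write $\omega_i=(x_i,y_i,\theta_i)$. The pattern is \textbf{uniform} if
\begin{enumerate}
\item for each $(p,q)\in[Q]\times[H]$, exactly $m$ indices have $(x_i,\theta_i)=(p/Q,q/H)$;
\item all the images lie in $\{y\ge3\}$.
\end{enumerate}
\end{definition}

\subsection{The general estimate}

\begin{theorem}[Exponent conversion]\label{thm:conversion}
Let $\cX$ be a $w$-configuration, and let $m,Q,H$ be integers with
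\begin{equation}\label{eq:hyp}
2\le m\le w\,\#\cX/C_0,\qquad Q,H\ge C_0/w.
\end{equation}
Put
\[
u_0:=1+\frac{\log m}{\log(QH)},\qquad s_0:=1+\frac{\log(mH)}{\log(QH)},
\]
and let $s_0<s\le2$ and $\eps>0$.
\begin{enumerate}
\item There is a compact $s$-regular set $K\subset\R^2$ with $\dim\Sol_\theta(K)\ge u_0-\eps$ for every $\theta\in[0,1]$.
\item If $s<2$, the same bound holds for a strongly separated self-affine set which is $s'$-regular for some $s'$ with $|s'-s|<\eps$.
\end{enumerate}
\end{theorem}

\section{From Configurations to Uniform Patterns}\label{sec:uniform}

The passage has two steps. The first creates a pattern with the right number of maps. The second redistributes the maps over positions and slopes, at a cost that disappears in the exponents.

\subsection{Stacking}

\begin{lemma}\label{lem:stack}
Under \eqref{eq:hyp}, there is a $(Q,H,m)$-pattern in $U_1$ whose images lie in the interior of $U_1$.
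\end{lemma}

\begin{proof}
The map with base point $(\frac12,\frac12,\frac12)$ and ratios $(\frac1{20},\frac1{20})$ carries $\cX$ to a $w'$-configuration $\cX'\subset[\frac14,\frac34]^3$, where $w':=w/400$. By \eqref{eq:hyp}, we have $Q,H\ge100/w'$ and $m\le w'\#\cX'/100$. For each $\alpha=(x,y,\theta)\in\cX'$, take the maps with ratios $(1/Q,1/H)$ and base points
\[
\Big(x,\ y+\frac{3j}{QH},\ \theta\Big),\qquad j\in\Z,\quad 0\le j<\frac{w'QH}{100}.
\]
Every point in the image of $U_1$ under one of these maps is within $w'/20$ of $\alpha$ in each coordinate. Hence the images lie in the interior of $U_1$. Moving both arguments of $D$ by this amount inside $U_1$ changes $D$ by at most $5w'/20$. Images attached to different elements of $\cX'$ are therefore unlinked.

Now consider two maps attached to the same $\alpha$, with indices $j\ne j'$. By \eqref{eq:group}, the value of $D$ at the images of $\beta,\beta'\in U_1$ is
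\[
\frac{3(j'-j)+D(\beta,\beta')}{QH}.
\]
This is nonzero because $|D(\beta,\beta')|\le2$. We have produced at least $mQH$ maps, and we discard the surplus.
\end{proof}

\subsection{Equidistribution in position and slope}
The base points just constructed may occupy very few positions and slopes. However, there are $m$ times as many maps as there are residue classes modulo $(Q,H)$. An arbitrarily small perturbation can therefore make the base points equidistributed modulo a fine lattice, and this property survives iteration.

\begin{lemma}\label{lem:uniform}
Suppose there is a $(Q,H,m)$-pattern in $U_1$ whose images lie in the interior of $U_1$. Then there is an integer $h\ge6$ such that, whenever $m^k\ge h$, there is a uniform $(hQ^k,\,H^k,\,\lfloor m^k/h\rfloor)$-pattern in $U_h$.
\end{lemma}

\begin{proof}
\emph{Step 1: perturbation.} Give each index a label in $\Z/Q\Z\times\Z/H\Z$, using every label exactly $m$ times. By compactness, the hypothesis is stable under small movements of the base points. Fix a large integer $T$. Moving $x_i$ and $\theta_i$ by at most $1/T$, we may assume that
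\[
x_i=\frac{p_i}{TQ},\qquad\theta_i=\frac{q_i}{TH},
\]
where $(p_i,q_i)\in\Z^2$ reduces to the label of $i$. Put $h:=6T^4$.

\emph{Step 2: iteration.} For a word $v=i_1\cdots i_k$, let $\Psi_v:=\Psi_{i_1}\circ\cdots\circ\Psi_{i_k}$. The sets $\Psi_v(U_1)$ lie in the interior of $U_1$. They are pairwise unlinked, as one sees by applying \eqref{eq:group} at the first letter where two words differ. The first and third coordinates of the base point of $\Psi_v$ are $p_v/(TQ^k)$ and $q_v/(TH^k)$, where
\[
p_v:=\sum_{j=1}^kQ^{k-j}p_{i_j},\qquad q_v:=\sum_{j=1}^kH^{k-j}q_{i_j}.
\]
Each residue class $(p,q)$ modulo $(Q^k,H^k)$ contains $(p_v,q_v)$ for exactly $m^k$ words. Indeed, the class determines the label of $i_k$, which leaves $m$ choices for that letter. For each choice, the word $i_1\cdots i_{k-1}$ must represent the class of $\big((p-p_{i_k})/Q,\,(q-q_{i_k})/H\big)$ modulo $(Q^{k-1},H^{k-1})$, and the claim follows by induction.

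\emph{Step 3: folding.} Apply the dilation $\Psi_0^{T,T}(x,y,\theta)=(Tx,T^2y,T\theta)$. The images now lie in $[0,T]\times[0,T^2]\times[0,T]$. Sort the words into groups according to
\[
(a,b):=\big(\lfloor p_v/Q^k\rfloor,\ \lfloor q_v/H^k\rfloor\big)\in[T]^2.
\]
To the group $(a,b)$ apply the further map
\[
\Psi^{1,1}_{(-a,\,c_{ab},\,-b)}(x,y,\theta)=(x-a,\ c_{ab}+y-bx,\ \theta-b),
\qquad c_{ab}:=5T^2(1+aT+b).
\]
Let $\Phi_v$ be the composition of $\Psi_v$ with these two maps. Within one group, the sets $\Phi_v(U_1)$ remain unlinked. Their points satisfy $|x|\le T$, $|\theta|\le T$ and $|y-c_{ab}|\le T^2$. Between different groups we thus have
\[
|D|\ge5T^2-2T^2-T\cdot2T>0.
\]
Consequently, all the sets $\Phi_v(U_1)$ are pairwise unlinked, and they lie in $\{3\le y\le h\}$. The map $\Phi_v$ has ratios $(TQ^{-k},TH^{-k})$. Its base point has the form $(p/Q^k,\,y_v,\,q/H^k)$, and by Step 2 each $(p,q)\in[Q^k]\times[H^k]$ occurs exactly $m^k$ times.

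\emph{Step 4: adjusting the height.} For $j\in[h]$, let $\Xi_j$ be the map with base point $(j/(Th),0,0)$ and ratios $(1/(Th),1/T)$. It sends $U_h$ into $U_1$. For each $(p,q)$, assign each value $j\in[h]$ to $\lfloor m^k/h\rfloor$ of the corresponding $m^k$ words, using no word twice, and discard the remaining words.

If $j$ is assigned to $v$, then $\Phi_v\circ\Xi_j$ has ratios $(1/(hQ^k),1/H^k)$. The first and third coordinates of its base point are
\[
\frac{hp+j}{hQ^k}\qquad\text{and}\qquad\frac q{H^k}.
\]
Its image of $U_h$ is contained in $\Phi_v(U_1)$, and has first and third coordinates in $[0,1]$. These maps form the required uniform pattern.
\end{proof}

\section{Block Propagation on the Cylinder Tree}\label{sec:propagation}

Throughout Subsections \ref{sub:tree}--\ref{sub:sol} we fix a uniform $(Q,H,m)$-pattern in $U_h$, and we write
\[
\delta:=\frac1{QH},\qquad R:=[0,1]\times[0,h],\qquad F:=[0,1]^2.
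\]
The intervals $[p/Q,(p+1)/Q]$, $p\in[Q]$, are called \emph{columns}.

\subsection{Active letters, ballast and cylinders}\label{sub:tree}
The maps of the pattern are the \textbf{active} letters. To control the dimension of the final set, we add \textbf{ballast} letters in the square $F$, which no relevant line meets.

Choose integers $L_1,L_2,\dots$ with
\begin{equation}\label{eq:L}
mH\le L_n\le mH+\frac{QH}{4h}.
\end{equation}
The alphabet $\cA_n$ consists of all active letters, together with the maps with ratios $(1/Q,1/H)$ and base points
\[
\big(p/Q,\ h\delta(4j+2\epsilon_p),\ 0\big),\qquad p\in[Q],\quad j\in[L_n-mH].
\]
Here $\epsilon_p\in\{0,1\}$ is the parity of $p$. Let $S_i$ be the planar part of $\Psi_i$. For ballast letters, the rectangles $S_i(R)$ are pairwise disjoint and contained in $F$. Two properties follow.

\begin{itemize}
\item[(P1)] The parallelograms $S_i(R)\subset R$, $i\in\cA_n$, are pairwise disjoint, and exactly $L_n$ of them lie over each column.
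\item[(P2)] If $i$ is active and $\alpha\in\Psi_i(U_h)$, then the line of $\alpha$ misses $F$ and misses $S_{i'}(R)$ for every $i'\in\cA_n\setminus\{i\}$.
\end{itemize}

To check (P2), note that the line has slope in $[0,1]$ and passes through a point of $R$ of height at least $3$. It therefore has height at least $2$ over $[0,1]$ and misses $F$. For active $i'$, the assertion follows from the unlinked condition. The disjointness in (P1) is a consequence.

For $v=i_1\cdots i_n\in\cA_1\times\cdots\times\cA_n$, put $S_v:=S_{i_1}\circ\cdots\circ S_{i_n}$ and define the \textbf{cylinder} $R_v:=S_v(R)$. It is a parallelogram over an interval of length $Q^{-n}$. Its vertical sides have length $h\delta^n$, and its other sides have slope $\theta_v\in[0,1]$. Moreover,
\begin{equation}\label{eq:box}
\Psi_v(U_h)=R_v\times[\theta_v,\theta_v+H^{-n}].
\end{equation}
Cylinders of equal depth are disjoint, and their diameters tend to zero with the depth. Our set is
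\[
K:=\bigcap_{n\ge1}\ \bigcup_{|v|=n}R_v.
\]

A \textbf{slab} of depth $n$ is the part of a depth-$n$ cylinder lying over a subinterval of length $\delta^n$. A slab has area $h\delta^{2n}$ and diameter at most $(h+2)\delta^n$, and every point of a cylinder belongs to one of its slabs. Fix $n_0$ with $(h+2)\delta^{n_0}\le\delta$.

\subsection{The mass of a ball}
The next lemma is the familiar computation for a Bedford--McMullen carpet with uniform fibres. The shears do not affect it.

\begin{lemma}\label{lem:mass}
Let $\cB_n\subset\cA_n$ contain exactly $\ell_n\ge1$ letters over each column. Let $K_\cB\subset K$ be the set of points with address in $\prod_n\cB_n$, and let $\nu$ be the measure on $K_\cB$ obtained by choosing the letters independently and uniformly. Then
\[
\nu(B(z,\rho))\approx\frac{\delta^n}{\ell_1\cdots\ell_n}
\qquad\text{for }z\in K_\cB,\quad\delta^{n+1}<\rho\le\delta^n.
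\]
\end{lemma}

\begin{proof}
A depth-$n$ cylinder with letters in $\cB_1,\dots,\cB_n$ has mass $Q^{-n}/(\ell_1\cdots\ell_n)$. Conditioned on this cylinder, the remaining base-$Q$ digits of the coordinate $x$ are independent and uniform. The part of the cylinder over a subinterval of length $\lambda$ therefore has mass $\lambda/(\ell_1\cdots\ell_n)$.

Each depth-$n$ cylinder meeting $B(z,\rho)$ has a slab inside $B(z,(h+3)\delta^n)$. Comparing areas shows that there are $O(1)$ such cylinders. Each contributes at most $2\delta^n/(\ell_1\cdots\ell_n)$, which proves the upper bound. For the lower bound, a slab of depth $n+n_0$ containing $z$ lies in $B(z,\rho)$, and the numbers $\ell_j$ are bounded by \eqref{eq:L}.
\end{proof}

\subsection{Solitary points}\label{sub:sol}
It is convenient to prove visibility relative to the larger set
\[
K^*:=K\cup\bigcup_vS_v(F),
\]
where $v$ ranges over all finite words, including the empty one.

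\begin{proposition}\label{prop:sol}
For every $\theta\in[0,1]$ there is a set $V_\theta\subset K$ such that
\[
V_\theta\subset\Sol_\theta(K^*)\qquad\text{and}\qquad\dim V_\theta=1+\frac{\log m}{\log(QH)}.
\]
In particular, $V_\theta\subset\Sol_\theta(K)$.
\end{proposition}

\begin{proof}
Write $\theta=\sum_{n\ge1}q_nH^{-n}$ with $q_n\in[H]$. Let $\cB_n$ be the set of active letters with $\theta_i=q_n/H$, and put $V_\theta:=K_\cB$. Uniformity of the pattern gives $\ell_n=m$. By Lemma \ref{lem:mass}, the set $V_\theta$ is Ahlfors regular of the stated dimension.

Let $z\in V_\theta$ have address $i_1i_2\cdots$, and let $v:=i_1\cdots i_n$ with $n\ge0$. Since $\theta_{vi_{n+1}}=\sum_{j\le n+1}q_jH^{-j}$, identity \eqref{eq:box} gives
\[
\Psi_v^{-1}(z,\theta)\in\Psi_{i_{n+1}}(U_h).
\]
Apply (P2) and map forward by $S_v$. We find that the line of slope $\theta$ through $z$ misses $S_v(F)$, and misses $R_{vi'}$ for every $i'\ne i_{n+1}$.

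This holds for every $n$. Hence the line misses every cylinder whose word is not a prefix of the address of $z$, and it misses $S_{v'}(F)$ for every word $v'$. The only point of $K^*$ on the line is $z$.
\end{proof}

\begin{lemma}\label{lem:two}
The set $K^*$ is compact and $2$-regular.
\end{lemma}

\begin{proof}
Each $S_v(F)$ lies in $R_v$, which meets $K$ and has diameter tending to zero with $|v|$. Thus $K^*$ is compact. We use Lebesgue measure on $K^*$, for which only the lower bound needs proof.

Let $z\in K^*$, let $\delta^{n+1}<\rho\le\delta^n$, and put $n':=n+n_0$. If $z$ lies in a cylinder $R_v$ of depth $n'$, then a slab through $z$ lies in $B(z,\rho)$ and meets $S_v(F)$ in area $\delta^{2n'}$. Otherwise $z\in S_v(F)$ for some $|v|<n'$. This parallelogram has width and vertical thickness at least $\delta^{n'}$, and slope in $[0,1]$. It therefore contains a parallelogram through $z$ of area $\delta^{2n'}$ and diameter at most $3\delta^{n'}$. In both cases $K^*\cap B(z,\rho)$ has area $\gtrsim\rho^2$.
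\end{proof}

\subsection{Proof of Theorem \ref{thm:conversion}}
Lemmas \ref{lem:stack} and \ref{lem:uniform} give, for a fixed $h$ and all large $k$, a uniform pattern with parameters
\[
(Q_k,H_k,m_k):=(hQ^k,\ H^k,\ \lfloor m^k/h\rfloor).
\]
As $k\to\infty$,
\[
\frac{\log m_k}{\log(Q_kH_k)}\to u_0-1,\qquad
\frac{\log(m_kH_k)}{\log(Q_kH_k)}\to s_0-1.
\]
For large $k$, Proposition \ref{prop:sol} therefore gives solitary sets of dimension at least $u_0-\eps$, whatever the choice of the numbers $L_n$. If $s=2$, take $L_n=m_kH_k$ and use the set $K^*$ and Lemma \ref{lem:two}.

Suppose $s_0<s<2$, and put $\lambda:=(Q_kH_k)^{s-1}$. For large $k$ we have
\[
m_kH_k\le\lambda\le Q_kH_k/(4h),
\]
so both $\lfloor\lambda\rfloor$ and $\lceil\lambda\rceil$ satisfy \eqref{eq:L}. Choose $L_n=\lceil\lambda\rceil$ if $L_1\cdots L_{n-1}\le\lambda^{n-1}$, and $L_n=\lfloor\lambda\rfloor$ otherwise. Then $L_1\cdots L_n$ stays within a factor $2$ of $\lambda^n$. Lemma \ref{lem:mass}, with $\cB_n=\cA_n$, shows that $K$ is $s$-regular. This proves (1).

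For (2), take $L_n=\lfloor\lambda\rfloor$ for every $n$. The alphabets then coincide, and $K$ is the attractor of the affine contractions $S_i$. It is strongly separated by (P1). By Lemma \ref{lem:mass} it is regular of dimension
\[
s'=1+\frac{\log\lfloor\lambda\rfloor}{\log(Q_kH_k)},
\]
which tends to $s$ as $k\to\infty$. \qed

\section{The Counting Function and the Upper Bound}\label{sec:upper}

We now prove Theorem \ref{thm:upper}. As in \cite{Orp,Dab}, the analytic input is the Sobolev regularity of typical projections. We compare the mass stacked in front of a visible point with its fluctuation between consecutive scales.

By scaling and rotation, we may assume that $E\subset[0,1)^2$ and consider only directions parallel to $(1,\theta)$ with $|\theta|\le1$, pointing to the right. Let $\mu$ be the regular measure on $E$, and put $\pi_\theta(x,y):=y-\theta x$. Fix $0<\sigma<s-1$ and $\eps>0$.

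\subsection{An $L^2$ estimate for the fluctuations}
Let $I_k(t)$ be the dyadic interval of length $2^{-k}$ containing $t$. For a measure $\nu$ on $\R$, put
\[
A_k\nu(t):=\frac{\nu(5I_k(t))}{5\cdot2^{-k}},
\]
where $5I$ is the concentric enlargement of $I$. Let $\mu^\tau$ be the restriction of $\mu$ to $\{x\ge\tau\}$, and define $g_k^\tau:=A_k(\pi_\theta\mu^\tau)$. For a dyadic interval $I$ of length $2^{-k}$, set
\[
\Lambda_k(I):=\max_{\tau\in2^{-k}\Z}\ \max_{t\in I}\ |g^\tau_{k+1}(t)-g^\tau_k(t)|.
\]

\begin{lemma}\label{lem:L2}
For almost every $\theta\in[-1,1]$ and all sufficiently large $k$, depending on $\theta$,
\[
\sum_I\Lambda_k(I)^2\le k^42^{k(1-\sigma)}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the restriction of $\mu$ to a Borel set. We have $\widehat{\pi_\theta\lambda}(\xi)=\widehat\lambda(-\theta\xi,\xi)$. Changing variables and using the Fourier formula for the Riesz energy gives
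\[
\int_{-1}^1\!\int_\R|\xi|^\sigma|\widehat{\pi_\theta\lambda}(\xi)|^2\,d\xi\,d\theta
\lesssim\iint\frac{d\lambda(z)\,d\lambda(z')}{|z-z'|^{1+\sigma}}
\lesssim\lambda(\R^2).
\]
The last step uses $1+\sigma<s$ and the upper regularity of $\mu$. Thus $\pi_\theta\lambda$ has a density $f\in L^2$ for almost every $\theta$. By Jensen's inequality and Plancherel's theorem,
\[
\|A_kf-f\|_2^2\lesssim\sup_{|v|\le3\cdot2^{-k}}\|f(\cdot+v)-f\|_2^2
\lesssim2^{-k\sigma}\int|\xi|^\sigma|\widehat f(\xi)|^2\,d\xi.
\]
Hence
\begin{equation}\label{eq:increment}
\int_{-1}^1\|(A_{k+1}-A_k)\pi_\theta\lambda\|_2^2\,d\theta\lesssim2^{-k\sigma}\lambda(\R^2).
\end{equation}

We handle the maximum over $\tau$ by the Rademacher--Menshov argument. For $\tau\in2^{-k}\Z$, the set $[\tau,\infty)\cap[0,1)$ is a disjoint union of at most $k+1$ dyadic intervals $J\subset[0,1)$ of length at least $2^{-k}$. Writing $\mu_J$ for the restriction of $\mu$ to $J\times\R$, we obtain
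\[
\max_\tau|g_{k+1}^\tau-g_k^\tau|^2\le(k+1)\sum_J|(A_{k+1}-A_k)\pi_\theta\mu_J|^2,
\]
where the sum is over all such $J$. The left side is constant on each half of each $I$, and $\sum_J\mu_J(\R^2)=(k+1)\mu(E)$. So \eqref{eq:increment} gives
\[
\int_{-1}^1\sum_I\Lambda_k(I)^2\,d\theta\lesssim k^22^{k(1-\sigma)}.
\]
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection{Stopping scales}
Fix $\theta$ as in Lemma \ref{lem:L2}. For $z=(x,y)\in E$, let $\tau_k$ be the least element of $2^{-k}\Z$ greater than $x$. Define
\[
G_k(z):=g_k^{\tau_k}(\pi_\theta z),\qquad\Lambda_k(z):=\Lambda_k(I_k(\pi_\theta z)).
\]
The function $G_k$ is a normalized count of the pieces of $E$ stacked in front of $z$ at scale $2^{-k}$.

\begin{lemma}\label{lem:stop}
If $z$ is visible, then $G_k(z)\le2^{\eps k}\Lambda_k(z)$ for infinitely many $k$.
\end{lemma}

\begin{proof}
We suppress $z$ and suppose that $\Lambda_k<2^{-\eps k}G_k$ for all large $k$. In particular, $G_k>0$ for these $k$. Replacing $\tau_k$ by $\tau_{k+1}$ in $g_{k+1}^{\tau_k}(\pi_\theta z)$ adds only mass lying within distance $O(2^{-k})$ of $z$. Therefore
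\[
G_{k+1}\le G_k+\Lambda_k+C2^{-k(s-1)}\le(1+2^{-\eps k})G_k+C2^{-k(s-1)},
\]
and the sequence $(G_k)$ is bounded.

Since $z$ is visible, the compact set $\pi_\theta(E\cap\{x\ge\tau_n\})$ does not contain $\pi_\theta z$. For each fixed $n$ we thus have $g_k^{\tau_n}(\pi_\theta z)=0$ for all large $k$. As $\tau_n\in2^{-k}\Z$ for $k\ge n$, telescoping gives, for large $n$,
\[
G_n\le\sum_{k\ge n}\Lambda_k\le\sum_{k\ge n}2^{-\eps k}G_k.
\]
It follows that the finite positive number $\Gamma_n:=\sup_{k\ge n}G_k$ satisfies $\Gamma_n\le\Gamma_n\sum_{k\ge n}2^{-\eps k}$. This is impossible for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
Put
\[
Z_k:=\{z\in E:G_k(z)\le2^{\eps k}\Lambda_k(z)\}.
\]
Fix a dyadic interval $I$ of length $2^{-k}$ such that $Z_k\cap\pi_\theta^{-1}(I)$ is nonempty. In this set, choose a maximal family $z_1,\dots,z_P$ whose first coordinates are $3\cdot2^{-k}$-separated, listed from left to right.

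The balls $B(z_j,2^{-k})$ with $j\ge2$ are disjoint, and all of their mass is counted by $G_k(z_1)$. Lower regularity gives
\[
P\lesssim1+2^{k(s-1)}G_k(z_1)\le1+2^{k(s-1+\eps)}\Lambda_k(I).
\]
By maximality, $P$ balls of radius $O(2^{-k})$ cover $Z_k\cap\pi_\theta^{-1}(I)$.

There are $O(2^k)$ relevant intervals $I$. By Cauchy--Schwarz and Lemma \ref{lem:L2}, the number of such balls needed to cover $Z_k$ is
\[
\lesssim2^k+2^{k(s-1+\eps)}\,2^{k/2}\,k^22^{k(1-\sigma)/2}\lesssim k^22^{k(s+\eps-\sigma/2)}.
\]
By Lemma \ref{lem:stop}, the visible part is contained in $\limsup_kZ_k$. Its dimension is therefore at most $s+\eps-\sigma/2$. Letting $\eps\downarrow0$ and $\sigma\uparrow s-1$ along sequences gives the bound $(s+1)/2$. \qed

\section{The Exponent Calculation and Principal Examples}\label{sec:examples}

It remains to find configurations of large excess. We give two. The first comes from Favard length, and the second gives the better exponent.

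\subsection{The four-corner Cantor set}
Let $\mathcal K$ be the set of sums $\sum_{k\ge1}4^{-k}a_k$ with $a_k\in\{0,3\}^2$. Marshall \cite{Mar} proves that, for every $\eps>0$,
\begin{equation}\label{eq:fav}
\Fav(\mathcal N_{4^{-N}}(\mathcal K))\lesssim_\eps N^{-1/5+\eps}.
\end{equation}
We need only that the left side tends to zero, which also follows from \cite{NPV} or from the Besicovitch projection theorem. The set $\mathcal K$ has one slope along which its cylinders do not hide one another, while it is nearly transparent along most other slopes.

\begin{proposition}\label{prop:fourcorner}
For large $N$ and $w=4^{-N}$, there is a $w$-configuration with excess $\gtrsim1/\Fav(\mathcal N_w(\mathcal K))$.
\end{proposition}

\begin{proof}
Let $P\subset\mathcal K$ be the set of the $4^N$ sums $\sum_{k\le N}4^{-k}a_k$. The form $y+2x$ maps the four digits to $0,3,6,9$, so its values on $P$ are $3w$-separated. Hence $P\times\{-2\}$ is a $w$-configuration.

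Take independent uniform random variables $b_1,\theta_1,\dots,b_J,\theta_J\in[0,1]$, and form the sheared copies
\[
\cX_j:=\{(x,\ y+b_j+\theta_jx,\ \theta_j-2):(x,y)\in P\}\subset[-3,3]^3.
\]
Each is a $w$-configuration, by \eqref{eq:group}. Suppose that $\alpha\in\cX_j$ comes from $(x,y)$ and that $\alpha'\in\cX_i$ comes from $(x',y')$, with $i\ne j$. Then
\[
D(\alpha,\alpha')=(y'+\lambda x')+b_i-b_j-(y+2x),\qquad\lambda:=2+\theta_i-\theta_j.
\]
Say that $\cX_i$ \emph{blocks} $\alpha$ if $|D(\alpha,\alpha')|<w$ for some $\alpha'\in\cX_i$. Averaging over $b_i$ bounds the conditional probability of this event by the length of the image of $\mathcal N_w(\mathcal K)$ under $(x',y')\mapsto y'+\lambda x'$. The variable $\lambda$ lies in $[1,3]$ and has density at most one. So the probability that $\cX_i$ blocks $\alpha$ is at most $C\Fav(\mathcal N_w(\mathcal K))$, with $C$ absolute.

Take $J:=\lfloor(2C\Fav(\mathcal N_w(\mathcal K)))^{-1}\rfloor$, and delete every element blocked by another copy. Each element survives with probability at least $1/2$. For some outcome, the survivors form a $w$-configuration with at least $J4^N/2$ elements.
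\end{proof}

This is already enough to disprove the conjecture. By \eqref{eq:fav}, we may fix $N$ so that the excess is at least $2C_0$. Take $m=2$ and $H=C_04^N$. Given $s\in(1,2]$, choose $Q\ge H$ so large that $s_0<s$. Since $u_0>1$, Theorem \ref{thm:conversion} gives an $s$-regular set whose visible parts have dimension greater than one on an arc of directions.

\subsection{Totally real fields}
A power gain in the excess comes from the following configuration, which we credit to Pohoata \cite{Poh}.

\begin{proposition}\label{prop:field}
For every $\gamma<1/2$ there are arbitrarily small $w$ admitting a $w$-configuration with excess at least $w^{-\gamma}$.
\end{proposition}

\begin{proof}
Choose a totally real number field contained in $\R$ whose degree $n$ satisfies $1/2-1/n>\gamma$. For example, one may use $\mathbb Q(\cos(2\pi/p))$ with $p$ a large prime. Let $\mathcal O$ be its ring of integers, and let $\|\xi\|$ be the largest absolute value of a conjugate of $\xi$. For large $M$, put
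\[
X:=\{\xi\in\mathcal O:\|\xi\|\le M\},\qquad
Y:=\{\zeta\in\mathcal O:\Tr\zeta=0,\ \|\zeta\|\le M^2\}.
\]
Counting points in lattices of ranks $n$ and $n-1$ gives $\#X\approx M^n$ and $\#Y\approx M^{2n-2}$. Define
\[
\cX:=\Big\{\Big(\frac\xi M,\ \frac{\xi^2+\zeta}{M^2},\ \frac{2\xi}M\Big):\xi\in X,\ \zeta\in Y\Big\}\subset[-2,2]^3.
\]
For distinct elements $\alpha,\alpha'\in\cX$,
\[
M^2D(\alpha,\alpha')=(\xi'-\xi)^2+\zeta'-\zeta.
\]
This algebraic integer is nonzero. If $\xi\ne\xi'$, its trace is $\Tr((\xi'-\xi)^2)>0$. If $\xi=\xi'$, it equals $\zeta'-\zeta\ne0$. Its norm therefore has absolute value at least one, while each of its conjugates has absolute value at most $6M^2$. It follows that
\[
|D(\alpha,\alpha')|\ge M^{-2}(6M^2)^{1-n}=:w.
\]
Finally, $w\,\#\cX\approx M^{n-2}\approx w^{-(1/2-1/n)}$, which exceeds $w^{-\gamma}$ for large $M$.
\end{proof}

\subsection{Completion of the main theorems}
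Let $s\in(1,2]$ and $0<\gamma<1/2$. Define $a\ge1$ by
\[
1+a:=\max\Big\{2,\ \frac3{2(s-1)}\Big\}.
\]
For a configuration from Proposition \ref{prop:field}, take
\[
m:=\lfloor w^{-\gamma}/C_0\rfloor,\qquad H:=\lceil C_0w^{-1}\rceil,\qquad Q:=\lceil C_0w^{-a}\rceil.
\]
Then \eqref{eq:hyp} holds for small $w$. As $w\to0$,
\[
s_0\to1+\frac{1+\gamma}{1+a}<s,\qquad u_0\to1+\frac\gamma{1+a}.
\]
As $\gamma\uparrow1/2$, the second limit tends to
\[
u_*(s):=1+\min\Big\{\frac{s-1}3,\ \frac14\Big\}.
\]
Hence both parts of Theorem \ref{thm:conversion} are available with any exponent smaller than $u_*(s)$.

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Apply part (2) of Theorem \ref{thm:conversion} with $s=7/4$, for which $u_*(s)=5/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
First let $d=2$. Part (1) of Theorem \ref{thm:conversion} gives an $s$-regular set $K$ with $\dim\Vis_e(K)\ge u_*(s)-\eps$ for all $e$ in a closed arc of length $\pi/4$.

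Let $e_1,\dots,e_8$ be equally spaced unit vectors. For each $j$, rotate $K$ so that its arc is centred at $e_j$, and translate it by $Te_j$, with $T$ large. The union $E$ of these eight disjoint copies is $s$-regular. The function $z\mapsto z\cdot e_j$ is at least $T-O(1)$ on the $j$th copy, and at most $T/\sqrt2+O(1)$ on the others. It increases along every ray whose direction lies in the $j$th arc. Such a ray starting on the $j$th copy therefore meets no other copy. Since the arcs cover the circle, $\dim\Vis_e(E)\ge u_*(s)-\eps$ for every $e$.

For $d\ge3$, let $E'$ be the planar example of dimension $s-d+2$, and put $E:=E'\times[0,1]^{d-2}$. This set is $s$-regular. If $e=(e',e'')$ with $e'\in\R^2\setminus\{0\}$, then
\[
\Vis_e(E)\supset\Vis_{e'/|e'|}(E')\times[0,1]^{d-2}.
\]
The right side has dimension at least $u_*(s-d+2)+d-2-\eps$, as required.
\end{proof}

\section*{Future Directions}

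Let $v(s)$ be the supremum, over compact planar $s$-regular sets $E$, of the essential supremum of $e\mapsto\dim\Vis_e(E)$. We have shown that
\[
\min\Big\{\frac{s+2}3,\ \frac54\Big\}\le v(s)\le\frac{s+1}2,\qquad1<s\le2.
\]
The theorem of Cohen, Pohoata and Zakharov \cite{CPZ} bounds the excess of a $w$-configuration by $w^{-1/2-o(1)}$. Better configurations therefore cannot improve the limiting exponents in Section \ref{sec:examples}. One would instead need patterns that do not arise by stacking, or a stronger upper bound.

Our maps are far from conformal, and this is essential, since the ratio $1/H$ is what allows each cylinder to serve its own range of slopes. The construction says nothing about the conjecture for self-similar sets.

\subsection*{Parameter table}
\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Parameter & Role & Size in the main example\\
\midrule
$w$ & Separation of the configuration & Small\\
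$m$ & Active letters per column and slope interval & $w^{-1/2+o(1)}$\\
$H$ & Number of slope intervals & $\approx w^{-1}$\\
$Q$ & Number of columns & $\approx w^{-a}$, $a\ge1$\\
$h$ & Height after folding & Fixed before $k$\\
$k$ & Iterations before folding & Large\\
$L_n$ & Letters per column at depth $n$ & Chosen to give dimension $s$\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AJJRS} I. Arhosalo, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a, M. Rams and P. Shmerkin, \emph{Visible parts of fractal percolation}, Proc. Edinb. Math. Soc. \textbf{55} (2012).

\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. \textbf{240} (2025).

\bibitem{Dab} D. D\k{a}browski, \emph{Visible parts and slices of Ahlfors regular sets}, Discrete Anal. (2024).

\bibitem{FF} K. J. Falconer and J. M. Fraser, \emph{The visible part of plane self-similar sets}, Proc. Amer. Math. Soc. \textbf{141} (2013).

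\bibitem{JJMO} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a, P. MacManus and T. C. O'Neil, \emph{Visible parts and dimensions}, Nonlinearity \textbf{16} (2003).

\bibitem{JJSW} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a, V. Suomala and M. Wu, \emph{On dimensions of visible parts of self-similar sets with finite rotation groups}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem{LZ} A. Logunov and D. Zakharov, \emph{A fractal-like configuration of point-line pairs for the minimal distance problem}, preprint, 2025.

\bibitem{Mar} C. Marshall, \emph{Improved power laws for the Favard length problem in all dimensions}, arXiv:2509.02882.

\bibitem{Mat04} P. Mattila, \emph{Hausdorff dimension, projections, and the Fourier transform}, Publ. Mat. \textbf{48} (2004).

\bibitem{NPV} F. Nazarov, Y. Peres and A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz \textbf{22} (2010), 82--97.

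\bibitem{Orp} T. Orponen, \emph{On the dimension of visible parts}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{Poh} C. Pohoata, \emph{The sharp exponent for the minimal distance problem}, preprint, 2026 (cited from memory).

\bibitem{Rossi} E. Rossi, \emph{Visible part of dominated self-affine sets in the plane}, Ann. Fenn. Math. \textbf{46} (2021).

\end{thebibliography}

\end{document}
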